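# A uniformly convex space that is not arbitrarily distortable

Claude

*Autonomous unpublished manuscript*

*For every $\lambda>1$ we construct a separable uniformly convex Banach space that is not $\lambda$-distortable.*

Banach spaces are real, and subspaces are closed and infinite dimensional. Given an equivalent norm $|\cdot|$ on $X$ and a subspace $Z$, put
$$\operatorname{osc}(Z)=\sup\{|y|/|z|\;;\ y,z\in Z,\ \|y\|=\|z\|=1\}.$$
The space $X$ is *$\lambda$-distortable* when some equivalent norm has $\operatorname{osc}(Z)\ge\lambda$ for all $Z$, and *arbitrarily distortable* when this happens for every $\lambda$. James [J1] showed that $\ell_1$ and $c_0$ admit no distortion. The first arbitrarily distortable space is due to Schlumprecht [S], and Odell and Schlumprecht [OS] proved that $\ell_p$ is another one when $1<p<\infty$. Maurey [M] transferred their construction to a subspace of any space with nontrivial type and an unconditional basis. Tomczak-Jaegermann [T] removed the basis: every space with nontrivial type has an arbitrarily distortable subspace.

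Maurey points out at the end of [M] that one would rather distort the whole space. He also records the question of Milman and Tomczak-Jaegermann whether, in its stronger form, every space containing neither $\ell_1$ nor $c_0$ is arbitrarily distortable. We show that this fails even for uniformly convex spaces, so that the passage to a subspace in [T] cannot be avoided.

**Theorem.** *Let $2\le p<\infty$. There is a separable uniformly convex space $Y$ with the following property. For every equivalent norm on $Y$ and every $\lambda>4^{1/p}$, some subspace $Z$ isomorphic to $\ell_p$ has $\operatorname{osc}(Z)<\lambda$.*

Here is the plan. The space is built around vectors $x(w)$ indexed by *words*, which are decorated chains of partitions of an interval. Words whose partitions interlace and whose decorations match give close vectors for a first seminorm. A game then shows that any function of words is almost constant, up to this closeness, on the combinations of a suitable sequence. Finally we dominate the first seminorm by a superreflexive one, at a polynomial cost, and interpolate.

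Several ingredients have earlier models. Changing levels by one recalls Gowers' theorem on $c_0$ [G]. Interlacing alone is incompatible with reflexivity, by Kalton [K]. We escape this by taking the decorations in graphs of large girth, as in Erdős [E], and by letting them depend on the whole past, as in the coding of Maurey and Rosenthal [MR]. Our change of root in a tree is that of Pytlik and Szwarc [PS], and the weights on the roots are suggested by the Ramsey partitions of Mendel and Naor [MN]. Merging finitely many norming structures into one goes back to Johnson [Jo] and to Pisier and Xu [PX].

* * *

Let $q$ be the conjugate exponent of $p$. The letter $C$ denotes constants depending only on $p$. Until the end of Lemma 7 we fix an integer $R$, large in terms of $p$, and set
$$D=R^2,\qquad K=200D .$$
Dyadic intervals are those of the form $(j2^{-k},(j+1)2^{-k}]\subset(0,1]$.

We define by induction on $n\ge2$ a finite set $\Omega_n$ of *keys* and a finite directed graph $G_n$. A *state* is a nonempty sequence $h=(t_j,\ell_j,n_j,\omega_j)_{j\le m}$ with
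$$0<t_1<\dots<t_m\le1,\quad 0\le\ell_j\le K,\quad 2\le n_1<\dots<n_m,\quad t_j\in2^{-n_j}\mathbb Z,\quad \omega_j\in\Omega_{n_j},$$
the $\ell_j$ and $n_j$ being integers. The $t_j$ are the *cuts* of $h$, and $n_j$ is the *position* of $t_j$. We write $t(h)=t_m$, call $n_m$ the position of $h$, and denote by $h|t_j$ the initial segment ending at $t_j$. The *level* $\ell_h(t)$ of $t\in[0,t(h)]$ is $0$ for $t=0$, is $\ell_j$ for $t=t_j$, and is $K+1$ otherwise. A *germ* is a state whose last key has been left out. The vertices of $G_n$ are the states of position $n$.

Let $h,h'$ be germs of position $n$. A *link* from $h$ to $h'$ is a pair $(\varphi,\sigma)$, where $\varphi$ is an increasing affine map taking $(0,1]$ onto a dyadic interval and $\sigma=\pm1$, such that

(a) $\varphi(t(h'))=t(h)$, and $\ell_{h'}(t)\le\ell_h(\varphi(t))\le\ell_{h'}(t)+1$ for $0\le t\le t(h')$;

(b) if $0<t<t(h')$ and $\varphi(t)$ is a cut of $h$, then one of the earlier graphs has an edge labelled $(\varphi,\sigma)$ from $h|\varphi(t)$ to $h'|t$.

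There are finitely many germs of position $n$. There are also finitely many links, because $\varphi(0)$ is $0$ or a cut of $h$.

**Lemma 1.** *We can choose $\Omega_n$ and $G_n$ as follows. Each edge from $(h,\omega)$ to $(h',\omega')$ is labelled by a link from $h$ to $h'$. Ignoring directions, $G_n$ has no cycle of length at most $K$, loops and double edges included. For every link from $h$ to $h'$ and all $A,A'\subset\Omega_n$ of density at least $1/n$, some edge with this label goes from $\{h\}\times A$ to $\{h'\}\times A'$.*

Proof: Let $|\Omega_n|=m$. For each link and each pair of keys, include the corresponding edge independently with probability $20n^2/m$. Given a link and $A,A'$, the number of suitable edges has mean at least $20m$, so it is at least $10m$ outside an event of probability $e^{-5m/2}$. There are only $4^m$ pairs $A,A'$. The expected number of cycles of length at most $K$ is bounded independently of $m$. So for large $m$ there is an outcome where all these counts are at least $10m$ and there are fewer than $m$ short cycles. Delete one edge from each short cycle. ∎

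Let $\Gamma$ be the following undirected graph, with distance $d$. Its vertices are the triples $(h,I,\epsilon)$, where $h$ is a state, $I$ is a dyadic interval with right endpoint $t(h)$, and $\epsilon=\pm1$. Each edge from $h$ to $h'$ labelled $(\varphi,\sigma)$ joins $(h,\varphi(I),\epsilon)$ to $(h',I,\sigma\epsilon)$. The *rank* of $(h,I,\epsilon)$ is the larger of the levels of the two endpoints of $I$.

Adjacent vertices have the same position, and their ranks differ by at most one. A non-backtracking walk in $\Gamma$ projects to a non-backtracking walk in some $G_n$. Hence balls of radius less than $K/2$ are trees, and distinct vertices with the same state are at distance more than $K$.

A *word* $w$ consists of the following data:

- finite partitions $\mathcal P_0,\dots,\mathcal P_K$ of $(0,1]$ into dyadic intervals, each piece of $\mathcal P_{i+1}$ being a proper subset of a piece of $\mathcal P_i$;
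- a sign for each piece of $\mathcal P_0$, these pieces being called *blocks*;
- a position and a key for each *cut*, that is, each right endpoint of a piece of $\mathcal P_K$, with positions increasing from left to right.

The level of a cut is the least $i$ for which it is an endpoint in $\mathcal P_i$. We require that the cuts of each block, rescaled to $(0,1]$, form a state. Reversing all signs gives a word $\bar w$. The pieces of $\mathcal P_{50D}$ are called *segments*.

A *mark* of $w$ is a dyadic interval $I$, contained in a block, whose right endpoint is a cut. It defines a vertex $w[I]$ of $\Gamma$: rescale the block, and take its state up to $\sup I$, the image of $I$, and the sign of the block. The rank of $I$ is that of $w[I]$. For $i\le K$, a mark of rank at most $i$ is a union of pieces of $\mathcal P_i$, and a mark of larger rank is properly contained in one piece. Since the position determines the cut,
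$$d(w[I],w[J])>K\ \text{ if }I\ne J,\qquad d(w[I],\bar w[J])>K. \tag{1}$$

**Lemma 2.** *(i) Let $I,J$ be marks in one segment of $w$, with $\sup J\le\sup I$ and $J$ of rank at most $160D$. Every walk of length at most $40D$ from $w[I]$ has a* shadow*, which is a walk of the same length from $w[J]$ with the following property. Whenever the first walk is at $g[I']$ for a word $g$, the shadow is at $g[\chi(J)]$, where $\chi$ is the increasing affine map with $\chi(I)=I'$.*

*(ii) Let $P_1,P_2$ be disjoint marks of $w$ with ranks between $90D$ and $110D$. If $d(w[P_j],g[I_j])\le10D$ for $j=1,2$, then $I_1$ and $I_2$ are disjoint.*

Proof: (i) We transport $J$ along the walk by the labels. After $j$ steps, at a state $h$, we claim that its image $J_j$ is a dyadic subinterval of $(0,t(h)]$, that $\sup J_j$ has level at most $160D+j$, and that all points of $(\inf J_j,t(h))$ have level more than $50D-j$. This holds for $j=0$.

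If the next edge is directed away from $h$, with label $(\varphi,\sigma)$, then $\varphi(0)$ has level at most $1$. Thus $\varphi(0)\le\inf J_j$ and $J_j$ can be pulled back. If the edge is directed towards $h$, we push $J_j$ forward. In both cases (a) gives the claim for $j+1$. The right endpoint of the transported interval is a cut of both states, so by (b) their truncations there are joined by an edge with the same label. These truncations, with the intervals $J_j$ and unchanged signs, form the shadow.

(ii) Otherwise we may suppose $I_1\subset I_2$. The shadow of a path from $g[I_2]$ to $w[P_2]$ leads from $g[I_1]$ to some $w[J]$ with $J\subset P_2$. Then $w[J]$ and $w[P_1]$ have the same position, so $\sup P_1=\sup J\in P_2$, a contradiction. ∎

* * *

We come to the vectors and to the first seminorm. Let $V$ be the space of functions on $\Gamma$ spanned by the $\delta_{w[P]}$, where $w$ is a word and $P\in\mathcal P_{100D}(w)$. These vertices have rank $100D$. Put
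$$x^+(w)=\sum_{P\in\mathcal P_{100D}}|P|^{1/p}\,\delta_{w[P]},\qquad x(w)=x^+(w)-x^+(\bar w).$$

For $|\zeta|<1$ let $z=z(\zeta)=(1-\sqrt{1-\zeta^2})/\zeta$. This is the generating function of the first time the simple random walk reaches $1$. We have
$$|z|\le|\zeta|,\qquad |1-z^2|\le\sqrt2\,(1-|z|^2). \tag{2}$$
For the second inequality, note that $y=(1-z)/(1+z)$ and $y^2=(1-\zeta)/(1+\zeta)$ both have positive real part, and that $|1-z^2|/(1-|z|^2)=|y|/\operatorname{Re}y$.

For a power series $f$ in $\zeta$, let $[f]_r$ be the sum of its terms of degree less than $r$. Set $\psi(j)=[z^j]_{R+1}(1)$. This is the probability that the walk reaches $j$ within $R$ steps. Thus $\psi(0)=1$, $\psi(j)=0$ for $j>R$, and by the reflection principle $0\le\psi(j)-\psi(j+1)\le R^{-1/2}$. For a word $g$ and $x\in V$ define
$$F_g(x)=\sum_{I\text{ mark of }g}|I|^{1/q}\sum_v\psi\bigl(d(g[I],v)\bigr)\,x(v),\qquad \|x\|_0=\sup_g|F_g(x)|.$$

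Say that $w$ is a *neighbour* of $w'$ if $\mathcal P_i'$ refines $\mathcal P_i$ for all $i$, $\mathcal P_{i+1}$ refines $\mathcal P'_i$ for $i<K$, and $w[I]$ is adjacent to $w'[I]$ for every common mark $I$.

**Lemma 3.** *We have $\|x(w)\|_0\ge1$. If $w$ is a neighbour of $w'$, then $\|x(w)-x(w')\|_0\le4R^{-1/2}$.*

Proof: By (1), $F_w(x(w))=\sum|P|=1$. For the second assertion fix $g$, and let $\theta(v)=\psi(\min_I d(g[I],v))$. Below, $P'$ runs over $\mathcal P'_{100D}$ and $P$ is the piece of $\mathcal P_{100D}$ containing $P'$. If some $g[I]$ lies within $R+1$ of $w[P']$, it is unique by (1), and we write $I=I(P')$. These intervals are disjoint by Lemma 2 (ii).

If $w[P]$ is within $R$ of $g[I]$, Lemma 2 (i) shows that $I(P')$ exists for all $P'\subset P$, and that $|I(P')|/|P'|=|I|/|P|$. Therefore
$$F_g\bigl(x^+(w')-x^+(w)\bigr)=\sum_{P'}|P'|^{1/p}|I(P')|^{1/q}\bigl(\theta(w'[P'])-\theta(w[P])\bigr),$$
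the sum being over those $P'$ for which $I(P')$ exists. By Hölder's inequality, and since $w'[P']$ is adjacent to $w[P']$, its modulus is at most
$$R^{-1/2}+\Bigl(\sum_{P'}|P'|\,\bigl|\theta(w[P'])-\theta(w[P])\bigr|^p\Bigr)^{1/p}.$$
In each segment $\theta(w[J])$ is a nonincreasing function of $\sup J$, by Lemma 2 (i), with values in $[0,1]$. So a segment contributes to the last sum at most the largest length of its pieces $P$, which is at most $2^{-50D}$ times its own length. The total is thus at most $R^{-1/2}+2^{-50D/p}\le2R^{-1/2}$. The same applies to $\bar w$ and $\bar w'$. ∎

* * *

Next is the Ramsey argument. Fix an integer $B\ge1$. A finite sequence $b=(b_1,\dots,b_m)$ is *admissible* if $|b_n|^p=2^{-k_n}$ with integers $0\le k_n\le B+n$, and $\sum|b_n|^p=1$.

Suppose that $w_1,w_2,\dots$ are words, that all positions in $w_n$ precede those in $w_{n+1}$, and that the blocks of $w_n$ have length at most $2^{-B-n}$. Rescale $w_n$ to length $|b_n|^p$, multiply its signs by the sign of $b_n$, and concatenate. The condition on the blocks ensures that their images are dyadic. We obtain a word $w(b)$ with
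$$x(w(b))=\sum b_n\,x(w_n).$$

**Lemma 4.** *Let $f_1,f_2$ be bounded real functions on words and let $\varepsilon>0$. There are numbers $c_j\ge\inf f_j$ and words $w_n$ as above such that, for every admissible $b$ and $j=1,2$, the word $w(b)$ has a neighbour where $f_j\ge c_j-\varepsilon$ and a neighbour where $f_j\le c_j+\varepsilon$.*

Proof: Two players, Blue and Red, build a word from left to right. At each moment there are dyadic intervals
$$P_0\supset Q_0\supset P_1\supset Q_1\supset\dots\supset Q_{K-1}\supset P_K,\qquad P_{i+1}\ne Q_i .$$
The time $t$ starts at $0$. In each round, the intervals ending at $t$ (all of them, in the first round) are replaced, in the order written, by intervals with left endpoint $t$. Blue chooses the $P_i$, and a sign with each $P_0$. Red chooses the $Q_i$.

The time then moves to $\sup P_K$, which must receive a position $n$ and a key $\omega$. Call $(n,\omega)$ legal if $n$ exceeds the earlier positions and the pair produces a state; this holds for all large $n$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. A set of legal pairs is *large* if, for $\mathcal U$-most $n$, it contains $(n,\omega)$ for at least half of the keys $\omega\in\Omega_n$. Red proposes a large set and Blue picks a pair from it. The play stops when $t=1$, and the intervals $P_i$ then form a word $w$.

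Given $f$ and $c$, Red wins a finite play if $f(w)\ge c$, and Blue wins it otherwise. An infinite play is lost by the player in charge of the first of $P_0,Q_0,P_1,\dots$ that is replaced infinitely often. The winning set is Borel, so the game is determined [Ma]. Red wins if $c\le\inf f$, by taking $Q_i=P_i$. Blue wins if $c>\sup f$, by taking $P_0=(0,1]$ and cutting each $Q_i$ in halves. Let $c_j$ be the supremum of the $c$ for which Red wins with $f=f_j$. Fix winning strategies for Red at $c_j-\varepsilon$ and for Blue at $c_j+\varepsilon$, for $j=1,2$.

When a pair $(n,\omega)$ is due, each of the four strategies *accepts* a large set, in the sense that its opponent can bring about any pair of this set. For Red, it is the set she proposes. For Blue, take the set of all his answers to large sets. If it were not large its complement would be, and he would have to answer from the complement.

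Suppose $w_1,\dots,w_{n-1}$ have been built. We keep one play for each strategy and each $(b_1,\dots,b_n)$ with the prescribed moduli and $\sum|b_i|^p\le1$. It follows that strategy and has reached the time $\tau=\sum_{i<n}|b_i|^p$. We continue these finitely many plays together, identifying $(\tau,\tau+|b_n|^p]$ with $(0,1]$. Dyadic intervals of length at most $2^{-B-n}$ then correspond to dyadic intervals of the play.

We construct the current pieces $U_0\supset\dots\supset U_K$ of $w_n$, giving the sign $+$ to its blocks, and act as the opponent in every play. Against a Blue strategy we play $Q_i=U_i$. Against a Red strategy we play $P_i=U_i$, with the sign of $b_n$ when $i=0$. In each round, the intervals that are due are chosen in the following order, for $i=0,\dots,K$.

1. The Blue strategies choose their $P_i$.
2. We take for $U_i$ the largest dyadic interval starting at the current time that lies in the current $P_i$ of every Blue strategy, and is a proper subset of $U_{i-1}$ and of the current $Q_{i-1}$ of every Red strategy. For $i=0$ the last condition is replaced by $|U_0|\le2^{-B-n}$.
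3. If $i<K$, the Red strategies choose their $Q_i$.

It remains to give $\sup U_K$ a position and a key. Say that $P_K$ ends at this time in $m$ of the plays. Choose a position $n'>m$, beyond all earlier ones and legal for $w_n$, at which each of these $m$ strategies accepts at least half of the keys. By the nesting just arranged and by induction, there is a link $(\varphi,\sigma)$ from the germ of each of these plays to the germ of $w_n$. Here $\varphi$ describes how $U_0$ sits in $P_0$, and $\sigma$ is the product of the signs of $P_0$ and $b_n$. By Lemma 1, the keys for $w_n$ that receive no edge with this label from an accepted key have density less than $1/n'$. So one key for $w_n$ serves all $m$ plays, and in each play we bring about an accepted key joined to it.

The construction of $w_n$ terminates. Otherwise, consider the first kind of interval, in the order above, that is chosen infinitely often. It is not $U_i$, for the constraints on $U_i$ would eventually be fixed, and rule 2 exhausts fixed constraints in finitely many steps. So it is the $P_i$ of a Blue strategy or the $Q_i$ of a Red strategy. That strategy would then lose its play, which is impossible.

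If $b$ is admissible, the four plays attached to $b$ are complete. Their words are neighbours of $w(b)$ and satisfy the required inequalities. ∎

* * *

We now construct the second seminorm. This is where we need the intervals to be dyadic, through the following estimate.

**Lemma 5.** *Let $(a_I)$ be finitely many vectors in a Banach space, indexed by dyadic intervals that all meet a given set of $m$ points. Then*
$$\Bigl\|\sum_I|I|^{-1/p}1_I\,a_I\Bigr\|_{L_p}\le C(1+\log m)\Bigl(\sum_I\|a_I\|^p\Bigr)^{1/p}.$$

Proof: Put $I$ in class $j$ if it contains at least $2^j$ and fewer than $2^{j+1}$ of the points. Two members of a class that lie in a third member must meet, so each class is a union of chains with disjoint supports. For a chain $I_1\supset I_2\supset\cdots$, the $L_p$-norm of the sum on $I_k\setminus I_{k+1}$ is at most $\sum_{i\le k}2^{-(k-i)/p}\|a_{I_i}\|$. Young's inequality bounds the chain, and we add the classes. ∎

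Let $L_k\le C(k+\log R)$ be the constant of Lemma 5 for $m=20D\,4^k$; we take it to be at least $1$.

Attach to every vertex of $\Gamma$ an infinite ray of new vertices. For $c,c'\in\Gamma$ at distance at most $2D$, the *line* $cc'$ is the union of the geodesic between them and their two rays. For $x\in V$, $c\in\Gamma$ and $d(u,c)<D$, put
$$\Phi_c(u)=\sum_v x(v)\,z^{d(u,v)} .$$
The sum is over those $v$ with $d(u,v)\le R$ for which $u$ lies on the half-line that starts from $v$ and runs out along the ray of $c$.

Let us change the root from $c$ to $c'$, assuming $d(u,c')\le D/2$. If $c=c'$, or if $u$ is not on the line $cc'$, then $\Phi_c(u)=\Phi_{c'}(u)$. Otherwise number the line $(u_j)_{j\in\mathbb Z}$ from the ray of $c$ towards that of $c'$, with $u_0=u$. Let $y_j$ be the sum of $x(v)z^{d(u_j,v)}$ over those $v$ within $R$ of $u_j$ whose nearest point on the line is $u_j$. Modulo $\zeta^{R+1}$ we have $\Phi_c(u_j)\equiv\sum_{i=0}^Rz^iy_{j+i}$ and $y_j\equiv\Phi_{c'}(u_j)-z\Phi_{c'}(u_{j-1})$. Hence
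$$\Phi_c(u_0)\equiv-z\,\Phi_{c'}(u_{-1})+(1-z^2)\sum_{j=0}^Rz^j\,\Phi_{c'}(u_j).$$
In all cases we write the result as
$$\Phi_c(u)\equiv\sum_{u'}\kappa_{c,c'}(u,u')\,\Phi_{c'}(u')\pmod{\zeta^{R+1}}. \tag{3}$$
The coefficient $\kappa_{c,c'}(u,u')$ is divisible by $\zeta^{d(u,u')}$. By (2),
$$\sum|\kappa_{c,c'}(u,u')|\,|z|^{-d(u,u')/2}\le1+\frac{|1-z^2|}{1-|z|^{1/2}}\le7, \tag{4}$$
whether the sum is over $u$ or over $u'$. It is essential that this bound does not depend on $R$.

Let $S=(g_1,\dots,g_{2^k})$ be a list of words. Its *centers* are the vertices $g_i[I]$. Let $d_i(u)$ be the minimum of $D$ and the distance from $u$ to the centers of $g_i$. Put
$$\beta_k=\frac{4(k+1)}D,\qquad \rho_k=e^{-8\beta_k},\qquad \mu_i(u)=\frac{e^{-\beta_kd_i(u)}}{\sum_je^{-\beta_kd_j(u)}},\qquad r(u)=\bigl(R+1-\min_id_i(u)\bigr)_+ .$$
Note that $\mu_i(u)\le e^{2\beta_kd(u,u')}\mu_i(u')$.

A triple $(i,I,u)$, with center $c=g_i[I]$, is *active* if $d(u,c)<D$, $r(u)>0$, and $u$ lies on a line determined by two centers, possibly equal. Such a vertex $u$ lies on a half-line that starts from $c$ and runs out along the ray of a center of some $g_j$ within $3D$ of $c$. The *name* of $u$ at $c$ is the pair $(j,d(u,c))$ with the least such $j$. By (1), distinct vertices have distinct names at $c$.

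We consider finitely supported arrays $a$ of polynomials in $\zeta$, indexed by the active triples. Polynomials are normed in $L_p$ of the circle $|\zeta|=\rho_k$, with normalized measure, and $\|a\|$ is the $\ell_p$-sum of the norms of the entries. By the theorem of M. Riesz, the truncations $[\,\cdot\,]_r$ have norm at most $C$. For a name $\nu$ and $t\in(0,1]$, put
$$Ha(i,\nu,t)=\sum_{I\ni t}|I|^{-1/p}\,a(i,I,u),\qquad \|Ha\|^p=\sum_{i,\nu}\int_0^1\|Ha(i,\nu,t)\|^p\,dt .$$
In the first sum, $u$ is the vertex named $\nu$ at $g_i[I]$, and the term is omitted if there is no such active triple. Finally, for $x\in V$, let
$$A_Sx\,(i,I,u)=\mu_i(u)^{1/p}\,[\Phi_{g_i[I]}(u)]_{r(u)},\qquad |x|_S=\bigl(\|HA_Sx\|^p+L_k^p\|A_Sx\|^p\bigr)^{1/p}.$$
Thus $|x|_S$ is the norm of a linear image of $x$ in an $L_p$-space. The array $A_Sx$ is carried by centers within $2D$ of the support of $x$, and these have rank between $98D$ and $102D$.

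**Lemma 6.** *(i) If $x=\sum_{P\in\mathcal P_{100D}(w)}\alpha_P\delta_{w[P]}$, then $|x|_S\le CL_kR^{1/p}\|\alpha\|_p$.*

*(ii) If $S$ consists of the single word $g$, then $|F_g(x)|\le CR\,|x|_S$ for all $x\in V$.*

Proof: (i) The vertices $w[P]$ lie in different components of $\Gamma$. Given $P$ and $i$, at most one center of $g_i$ is within $2D$ of $w[P]$. Then $w[P]$ contributes only to the vertices $u_0,\dots,u_R$ that begin its half-line towards the ray of this center. The $p$-th power of its contribution at $u_j$ is at most
$$C|\alpha_P|^p\mu_i(u_j)\rho_k^{jp}\le C|\alpha_P|^p\mu_i(w[P]).$$
Hence $\|A_Sx\|\le CR^{1/p}\|\alpha\|_p$. For each $i$, the marks carrying $A_Sx$ are disjoint by Lemma 2 (ii), so $\|HA_Sx\|=\|A_Sx\|$.

(ii) Each center has the name $\nu=(1,0)$ at itself, and $F_g(x)$ is the integral over $t$ of the value at $\zeta=1$ of $HA_Sx(1,\nu,t)$. A polynomial $f$ of degree at most $R$ satisfies $|f(1)|\le(R+1)\rho_0^{-R}\|f\|\le CR\|f\|$. ∎

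The next lemma is the main estimate.

**Lemma 7.** *There is a constant $C_0$, depending only on $p$, with the following property. If $S$ is a sublist of $S'$, their lengths being $2^k$ and $2^{k'}$ with $k'\le k+R$, then $|x|_S\le C_0|x|_{S'}$ for all $x\in V$.*

Proof: Primes refer to $S'$. We measure all polynomials on the circle $|\zeta|=\rho_{k'}$. For a polynomial of degree at most $R$, the $L_p$-mean on $|\zeta|=\rho$ divided by $\rho^R$ is nonincreasing in $\rho$. So this change costs a factor at most $(\rho_k/\rho_{k'})^R\le e^{32}$.

We first express $A_Sx$ in terms of $A_{S'}x$. If $r(u)>0$, the indices $i'$ with $d'_{i'}(u)>D/2$ have total weight at most $2^{k'}e^{-\beta_{k'}(D/2-R)}\le1/2$. So the remaining indices have total weight $m(u)\ge1/2$. Let $\xi=(i,I,u)$ be active for $S$ with center $c$, and let $\xi'=(i',I',u')$ be active for $S'$ with center $c'$. Put
$$T(\xi,\xi')=\frac{\mu'_{i'}(u)}{m(u)}\Bigl(\frac{\mu_i(u)}{\mu'_{i'}(u')}\Bigr)^{1/p}\kappa_{c,c'}(u,u')$$
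if $d(u,c')\le D/2$, and $T(\xi,\xi')=0$ otherwise. Define
$$Ta(\xi)=\Bigl[\sum_{\xi'}T(\xi,\xi')a(\xi')\Bigr]_{r(u)} .$$
Then $A_Sx=TA_{S'}x$, by averaging (3) over the roots $c'$. Indeed, each $u'$ occurring in (3) equals $u$ or lies on the line $cc'$, and is within $D/2+R$ of $c'$. So it gives an active triple unless $r'(u')=0$. The omitted terms and the truncations are harmless, because $d(u,u')+r'(u')\ge r(u)$.

Write $|T|=\alpha^{1/q}\gamma^{1/p}$, where, on the support of $T$,
$$\alpha=\frac{\mu'_{i'}(u)}{m(u)}\,|\kappa_{c,c'}(u,u')|,\qquad \gamma=\alpha\,\frac{\mu_i(u)}{\mu'_{i'}(u')}\le2\mu_i(u')\,|z|^{-d(u,u')/2}\,|\kappa_{c,c'}(u,u')| .$$
The last inequality uses $e^{4\beta_{k'}}\le|z|^{-1/2}$. By (1) and (4), the row sums of $\alpha$ are at most $7$ and the column sums of $\gamma$ are at most $14$. At each $\zeta$, Hölder's inequality gives
$$\Bigl|\sum_{\xi'}T(\xi,\xi')a(\xi')\Bigr|^p\le7^{p-1}\sum_{\xi'}\gamma(\xi,\xi')|a(\xi')|^p . \tag{5}$$
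Consequently $\|Ta\|\le C\|a\|$. It remains to show, for $a=A_{S'}x$, that
$$\|HTa\|\le C\bigl(\|H'a\|+L_{k'}\|a\|\bigr). \tag{6}$$
Nonzero entries of $T$ connect centers at distance less than $3D/2$, so from now on the arrays are carried by marks of rank between $96D$ and $104D$.

Let $\Delta$ be $6D$ or $8D$. The *$\Delta$-configuration* at a center $c$ of $S'$ consists of the indices $j$ for which $g_j$ has a center $c_j$ within $\Delta$ of $c$, together with all the distances $d(c_j,c_{j'})$. It determines the tree spanned by these centers and their rays. All the centers that enter the columns of $T$ and $\gamma$ belonging to $c'$ lie within $5D$ of $c'$. So, once vertices are replaced by their names, the $6D$-configuration at $c'$ determines these columns, as well as the numbers $r(u)$ for the rows they meet.

Call $g_i[I]$ *$\Delta$-quiet* if the $\Delta$-configuration is the same at all $g_i[J]$ with $J\subset I$ a mark of rank at most $100D+\Delta$. By Lemma 2 (i) and (1), a center within $2D$ of an $8D$-quiet center is $6D$-quiet.

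Let $I,J$ be marks of rank at most $108D$ in one segment of $g_i$, with $\sup J\le\sup I$. Take the shadows of the walks $c\to c_j\to c_{j'}$ and use (1). We see that every index present at $I$ is present at $J$, and that no distance is larger at $J$. So within a segment the configuration depends only on $\sup I$, and it changes at most $20D\,4^{k'}$ times as $\sup I$ increases. A mark that is not quiet contains a point where a change occurs. Applying Lemma 5 in each segment, we get
$$\|Hb\|\le L_{k'}\|b\| \tag{7}$$
for every array $b$ carried by centers that are not $\Delta$-quiet, and likewise for $H'$.

Write $a=a^\circ+a^\bullet$, where $a^\circ$ is the part on the $6D$-quiet centers. Then $Ta^\bullet$ is carried by centers that are not $8D$-quiet. By (7),
$$\|HTa^\bullet\|\le CL_{k'}\|a\|,\qquad \|H'a^\circ\|\le\|H'a\|+L_{k'}\|a\| .$$
So (6) will follow from $\|HTa^\circ\|\le C\|H'a^\circ\|$.

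Fix $i$, a piece $J\in\mathcal P_{104D}(g_i)$, and a name $\nu$. Let $\xi=(i,J,u)$ be the active triple with this name, if there is one. If $\xi'=(i',J',u')$ and $T(\xi,\xi')\ne0$, then the rank of $J'$ lies strictly between $102D$ and $106D$. Hence $H'a^\circ(i',\nu',\cdot)$ is constant on $J'$, where $\nu'$ is the name of $u'$. Call this constant $y(\xi')$. We claim that for $t\in J$,
$$HTa^\circ(i,\nu,t)=\Bigl[\sum_{\xi'}T(\xi,\xi')\Bigl(\frac{|J'|}{|J|}\Bigr)^{1/p}y(\xi')\Bigr]_{r(u)}, \tag{8}$$
the left side being zero if $\xi$ does not exist.

A term on the left comes from a mark $I\supset J$ and a quiet center $g_{i'}[I']$ near $g_i[I]$. By Lemma 2 (i), $g_i[J]$ is near some $g_{i'}[J']$ with $J'\subset I'$ and $|J'|/|J|=|I'|/|I|$. By quietness, the entries of $T$ and the orders of truncation at $(I,I')$ and at $(J,J')$ agree.

Conversely, a term on the right comes from a center $g_{i'}[J']$ near $g_i[J]$ and a quiet center $g_{i'}[I']$ with $I'\supset J'$. By quietness, $g_i$ has a center $g_i[I]$ near $g_{i'}[I']$. Its shadow must be $g_i[J]$ by (1), so $I\supset J$. The terms therefore match one to one, and (8) is proved.

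We remove the truncation in (8) at the cost of a constant, and apply (5). This gives
$$\int_J\|HTa^\circ(i,\nu,t)\|^p\,dt\le C\sum_{\xi'}\int_{J'}\int_{|\zeta|=\rho_{k'}}\gamma(\xi,\xi')\,|H'a^\circ(i',\nu',t')|^p\,dt',$$
the inner integral being for normalized measure. Now sum over $i$, $J$ and $\nu$. Consider a point $(i',\nu',t')$ where $H'a^\circ$ does not vanish. Then $t'$ lies in a quiet mark $I'$, which contains every relevant $J'$ through $t'$. For each $i$ there is at most one $J$ with $t'\in J'$, by Lemma 2 (ii). By quietness, the coefficients $\gamma(\xi,\xi')$ received by this point are distinct entries of one column at $I'$. Their sum is at most $14$. Thus $\|HTa^\circ\|\le C\|H'a^\circ\|$, which proves (6) and the lemma. ∎

* * *

We can now define the space. Fix an integer $M>(8C_0)^p$. For large $R\ge M$ and $x\in V$, put
$$\|x\|_1=R^2\Bigl(\sum_{k\ge0}2^{-k/M}\sup_{S\text{ of length }2^k}|x|_S^p\Bigr)^{1/p}.$$
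By Lemma 6, if $R$ is large enough,
$$\|x\|_0\le\|x\|_1,\qquad \Bigl\|\sum_P\alpha_P\delta_{w[P]}\Bigr\|_1\le R^3\|\alpha\|_p . \tag{9}$$
Let $E_R$ be the separable Banach space obtained from $(V,\|\cdot\|_1)$ by dividing out the kernel and completing. Let $X_1$ be the $\ell_p$-sum of the $E_R$ over all large $R$.

**Lemma 8.** *The space $X_1$ is superreflexive.*

Proof: Let $x_1,\dots,x_{2^M}\in V$. For each $k$ and $j$, choose a list of length $2^k$ for which $|x_j|_S^p$ is at least half its supremum. Let $S'_k$ be the concatenation of these $2^M$ lists. There is a linear map $\Theta$ into an $L_p$-space with
$$\|\Theta x\|^p=R^{2p}\sum_k2^{-(k+M)/M}|x|_{S'_k}^p\le\|x\|_1^p .$$
By Lemma 7, $\|\Theta x_j\|\ge\|x_j\|_1/(2C_0)$ for every $j$. Working coordinate by coordinate, we get such a map for any $2^M$ vectors in a dense linear subspace of $X_1$.

Suppose $X_1$ is not superreflexive. By James [J2], there are $2^M$ vectors $e_i$ in its unit ball and functionals $e_j^*$ in the dual ball with $e_j^*(e_i)=3/4$ for $j\le i$ and $e_j^*(e_i)=0$ otherwise. The averages of the $e_i$ over dyadic blocks form a dyadic martingale of length $M$ in the unit ball. After a small perturbation it lies in the dense subspace, and all its differences have norm at least $1/4$. Choose $\Theta$ for these differences, of which there are fewer than $2^M$ up to sign. Clarkson's inequality $\|f\|^p+\|e\|^p\le\frac12(\|f+e\|^p+\|f-e\|^p)$ in $L_p$ then gives $M(8C_0)^{-p}\le1$, a contradiction. ∎

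Let $X_0$ be the $\ell_p$-sum of the same spaces $E_R$, with the equivalent norms $\max(\|x\|_0,R^{-4}\|x\|_1)$. Then $X_1\subset X_0$, and we define $Y$ by real interpolation:
$$Y=(X_0,X_1)_{1/20,\,p}.$$
The space $Y$ is separable, since $X_1$ is dense in it. A superreflexive space has an equivalent uniformly convex norm [En]. So does $(X_0,X_1)_{\theta,p}$ when $0<\theta<1$, $1<p<\infty$ and one of the two spaces is uniformly convex [B]. Hence $Y$ has an equivalent uniformly convex norm. Moreover
$$C^{-1}\|x\|_{X_0}\le\|x\|_Y\le C\|x\|_{X_0}^{19/20}\|x\|_{X_1}^{1/20}.$$
By Lemma 3 and (9), the words belonging to the parameter $R$ satisfy
$$\|x(w)\|_Y\ge C^{-1},\qquad \|x(w)-x(w')\|_Y\le CR^{-1/4}\quad\text{when $w$ is a neighbour of $w'$}. \tag{10}$$

We finish the proof of the Theorem. Let $N_1$ be a uniformly convex norm on $Y$, let $N_2$ be any equivalent norm, and let $\varepsilon>0$ be small. By (10) there is $c>0$, independent of $R$, with $N_j(x(w))\ge c$ for $j=1,2$. Fix $R$ so large that neighbours are at distance at most $\varepsilon c$ in both norms.

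Apply Lemma 4 to $f_j(w)=N_j(x(w))$, with $\varepsilon c$ in place of $\varepsilon$ and an integer $B$ to be specified. With $y_n=x(w_n)$, we obtain $c_j\ge c$ such that
$$\Bigl|N_j\Bigl(\sum b_ny_n\Bigr)-c_j\Bigr|\le2\varepsilon c_j\quad\text{for all admissible }b. \tag{11}$$
By (9), we also have $N_j(\sum a_ny_n)\le\Lambda\|a\|_p$ for all finite real sequences $a$, where $\Lambda$ does not depend on $B$. Choose $\delta<1/4$ with $\Lambda\delta\le\varepsilon c$.

Let $m$ be a large integer, and let $Z$ be the closed span of the vectors $y_{km+1}+\dots+y_{km+m}$, $k\ge0$. Take a nonzero finite combination $x=\sum_{n\le n_0}a_ny_n$ of these vectors, so that $|a_n|^p\le\|a\|_p^p/m$. Define $\vartheta$ by $(1+\vartheta)/(1-\vartheta)=2^{1/p}$. We claim that, if $B$ and $m$ are large in terms of $\delta$, there are $s>0$, an admissible $b$, and numbers $|\vartheta_n|\le\vartheta$ with
$$\bigl\|\,s\,a-\bigl((1+\vartheta_n)b_n\bigr)_n\bigr\|_p\le\delta. \tag{12}$$

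For a given $s$ and each $n\le n_0$, write $sa_n=(1+\vartheta_n)b_n$ with $|\vartheta_n|\le\vartheta$ and $|b_n|^p$ a power of $2$. If this gives $|b_n|^p<2^{-B-n}$, or if $a_n=0$, take instead $|b_n|^p=2^{-B-n}$ and $\vartheta_n=0$. These exceptions cause an error of at most $2\cdot2^{-B/p}$ in $\ell_p$.

Let $s$ increase from $0$, changing the $b_n$ one at a time when there is a choice. The sum $\sum|b_n|^p$ starts below $2^{-B}$ and tends to infinity. As long as it is at most $1$ we have $s\|a\|_p\le2$, so each step increases it by at most $C/m+2^{-B}$. Stop just before it exceeds $1$. Then complete $b$ to an admissible sequence by further terms with $|b_n|^p=2^{-B-n_0}$ and $\vartheta_n=0$. This proves (12).

The vector $\sum\vartheta_nb_ny_n$ is $\vartheta$ times a convex combination of vectors $\sum\pm b_ny_n$, to all of which (11) applies. Hence
$$1-\vartheta-5\varepsilon\le N_j(sx)/c_j\le1+\vartheta+5\varepsilon\qquad(j=1,2).$$
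By (12), $s\|a\|_p$ lies between $1/2$ and $2$, so $Z$ is isomorphic to $\ell_p$. On $Z$, the ratio $N_2/N_1$ varies by a factor at most
$$\Bigl(\frac{1+\vartheta+5\varepsilon}{1-\vartheta-5\varepsilon}\Bigr)^2,$$
which tends to $4^{1/p}$ as $\varepsilon\to0$. The Theorem is proved. ∎

* * *

Some remarks and a question to conclude. By [T], every subspace of $Y$ has a further subspace that is arbitrarily distortable. The Theorem shows that these distortions cannot be assembled into distortions of $Y$, even in the presence of uniform convexity. In particular $Y$ is not sequentially arbitrarily distortable in the sense of [OS]. Since $N_1$ could have been any equivalent norm, the bound $4^{1/p}$ holds for every renorming of $Y$. Our construction provides no lattice structure, and we make no claim about the question on Banach lattices in [M].

The constant $4^{1/p}$ arises only from the last rounding. On the combinations $\sum b_ny_n$ with $b$ admissible, both norms are almost constant. The game would work with arbitrary intervals, but Lemma 5 requires them to be nested. We have therefore obtained a different space for each $\lambda>1$, and we do not know the answer to the following question: is there a single uniformly convex space that is not distortable at all?
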